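\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\HH}{\mathbf H}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}

\title[Splitting bundles with a gap in cohomology]{Splitting rank $r$ vector bundles on $\mathbb{CP}^n$\\ with a gap in cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
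We show that a holomorphic rank $r$ vector bundle on $\mathbb{CP}^n$ with any $r-1$ consecutive vanishing intermediate cohomology modules has the Chern classes of a sum of line bundles, and that it splits if it is semistable or if $n\geq 3r-3$. In particular, a rank two bundle splits as soon as a single one of these modules vanishes. This extends theorems of Horrocks, of Evans and Griffith, and of Kumar, Peterson and Rao, in which the position of the vanishing is prescribed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Topological vector bundles of small rank on $\CP^n$ are plentiful. Their Chern classes need not be those of a sum of line bundles, and need not determine the bundle. For instance, Opie \cite{Opie} proves that when $r$ and $c_1$ are even, each admissible list of Chern classes is carried by exactly two rank $r$ bundles on $\CP^{r+1}$. Bundles of corank two are counted in \cite{Hu,HO}, and Rees \cite{Rees} constructed nontrivial rank two bundles with zero Chern classes on $\CP^n$ for $n\geq 5$. Behind these computations lies a problem about holomorphic bundles.

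\begin{q}\label{q:main}
Which topological bundles of rank $r$ on $\CP^n$ have a holomorphic structure? What does the topological type force on such a structure?
\end{q}

Every rank two bundle on $\CP^3$ has a holomorphic structure \cite{AR}. For $n$ large compared with $r$, the expected answer is that only sums of line bundles do. For $r=2$ and $n\geq 7$, Hartshorne conjectured that every holomorphic bundle splits \cite{Har}. The survey \cite{ABH} discusses the history of the first part of Question~\ref{q:main}, which remains open.

Splitting is detected by the intermediate cohomology modules
\[H^i_*(E)=\bigoplus_{k\in\Z}H^i(\CP^n,E(k)),\qquad 1\leq i\leq n-1.\]
Horrocks \cite{Hor} proved that $E$ splits if all of them vanish. By the syzygy theorem of Evans and Griffith \cite{EG}, it is enough that the first $r-1$ vanish, or dually the last $r-1$. Vanishing in the middle of the range has been much harder to use, even in rank two \cite{KPR,MR}. We show that it restricts the topological type wherever it occurs, and that in a range containing Hartshorne's it forces splitting.

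We use the following terminology.

\begin{defn}\label{def:gap}
Let $E$ be a holomorphic bundle of rank $r\leq n$ on $\CP^n$, and let $h=c_1(\cO(1))$. The \emph{Chern roots} of $E$ are the complex numbers $\lambda_1,\ldots,\lambda_r$ such that $c(E)=\prod_i(1+\lambda_ih)$. A \emph{gap of length $g$} for $E$ is a set of $g$ consecutive integers $i\in\{1,\ldots,n-1\}$ for which $H^i_*(E)=0$.
\end{defn}

\begin{thm}\label{thm:main}
Let $E$ be a holomorphic bundle of rank $r\geq 2$ on $\CP^n$ with a gap $\Gamma$ of length $r-1$. Then:
\begin{enumerate}
\item[(i)] The Chern roots of $E$ are integers.
\item[(ii)] The bundle $E$ is a direct sum of line bundles in each of the following cases:
\begin{enumerate}
\item[(a)] $E$ is slope semistable;
\item[(b)] $n\geq 3r-3$;
\item[(c)] $\Gamma$ meets $\{1,2,n-2,n-1\}$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{rmk}
For every $r\geq 2$, the length $r-1$ is optimal in (i) and (ii)(a). The tangent bundle of $\CP^r$ is stable and has a gap of length $r-2$, and its Chern roots are the numbers $1-\zeta$ with $\zeta^{r+1}=1$, $\zeta\neq 1$. The only case in which we do not prove splitting is that of an unstable bundle with $r+4\leq n\leq 3r-4$ and $\Gamma\subset\{3,\ldots,n-3\}$.
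\end{rmk}

\begin{cor}\label{cor:main}
\mbox{}
\begin{enumerate}
\item[(i)] A rank two bundle on $\CP^n$ splits if $H^i_*(E)=0$ for one $i$ with $1\leq i\leq n-1$. More generally, a bundle of rank $r\geq 2$ splits if it has a gap of length $\max(r-1,3r-8)$.
\item[(ii)] A smooth subvariety $X\subset\CP^n$ of codimension two, with $n\geq 6$, is a complete intersection if $H^i_*(\mathcal I_X)=0$ for one $i$ with $1\leq i\leq n-2$.
\item[(iii)] Let $V$ be a topological bundle of rank $2\leq r\leq n$ on $\CP^n$. Suppose that some Chern root of $V$ is not an integer, or that $n\geq 3r-3$ and $V$ is not a sum of line bundles. Then every holomorphic structure on $V$ has at least $\lfloor (n-1)/(r-1)\rfloor$ nonzero intermediate cohomology modules.
\end{enumerate}
\end{cor}

We do not exhibit a topological bundle with no holomorphic structure. Part (iii) does show, for example, that a holomorphic structure on one of Rees's bundles would have all of its intermediate cohomology modules nonzero.

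Our second theorem assumes no vanishing. It says that the Chern classes of any holomorphic bundle tie together the syzygies of nearby cohomology modules. For a graded module $M$ over the homogeneous coordinate ring $S$ of $\CP^n$, write $\beta_{s,k}(M)=\dim\Tor^S_s(M,\C)_k$.

\begin{thm}\label{thm:betti}
Let $E$ be a holomorphic bundle of rank $r\geq 1$ on $\CP^n$, and let $k$ be an integer with $c_r(E(k))\neq 0$. Then for all $i$ and $s$,
\[\beta_{s,k}\big(H^i_*(E)\big)\leq\sum_{m=1}^{r-1}\Big(\beta_{s+m+1,k}\big(H^{i+m}_*(E)\big)+\beta_{s-m-1,k}\big(H^{i-m}_*(E)\big)\Big).\]
\end{thm}

Both theorems come from comparing two facts about the Hodge cohomology groups $H^*(\Omega^*\otimes E(k))$. These groups are annihilated by the top Chern class of $E(k)$. On the other hand, a gap produces classes in them that survive multiplication by a high power of $h$.

\subsection{Other related work}

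The theorem of Evans and Griffith gives the cases $1\in\Gamma$ and $n-1\in\Gamma$ of Theorem~\ref{thm:main}; see \cite{Ein} for a geometric treatment. Kumar, Peterson and Rao \cite{KPR} proved that a bundle of rank less than $n-1$ splits if $H^i_*(E)=0$ for all $2\leq i\leq n-2$, and that rank $n-1$ is also covered when $n$ is even. The first of these statements is contained in (ii)(c).

The closest recent work is that of Malaspina and Rao \cite{MR} on rank two bundles. They prove splitting on $\CP^8$ when $H^3_*(E)=H^4_*(E)=0$, and on $\CP^n$ with $n\geq 4k$ when the intermediate cohomology is confined to degrees $1$, $k$, $n-k$ and $n-1$. Corollary~\ref{cor:main}(i) asks for just one vanishing module, in any degree. For $r=2$ and $i=s=0$, Theorem~\ref{thm:betti} is in the spirit of Rao's comparison between the generators of $H^0_*(E)$ and the second syzygies of $H^1_*(E)$ \cite{Rao}.

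Several ingredients are classical. Lemma~\ref{lem:atiyah} is a form of the naturality of the Atiyah class \cite{Ati,BF}, and the complexes we use go back to Horrocks \cite{Hor}. The determinant identity behind Proposition~\ref{prop:odd} is a standard one in linear superalgebra. The restriction to a zero locus in the proof of Theorem~\ref{thm:complex}(c) follows the order ideal argument of \cite{EG}. The splitting criteria above hold in every characteristic, whereas our method needs characteristic zero.

\subsection{Outline}

In Section~\ref{sec:hodge} we prove two relations between Chern classes and Hodge cohomology. In Section~\ref{sec:complexes} we attach a pair of dual Hodge classes to each summand of a minimal complex, and deduce Theorem~\ref{thm:main}(i). In Section~\ref{sec:split} we prove Theorem~\ref{thm:main}(ii) and Corollary~\ref{cor:main}, together with a bound on the degeneracy loci of graded complexes. Section~\ref{sec:betti} contains the proof of Theorem~\ref{thm:betti}. In Appendix~\ref{app:horrocks} we recall how a gap gives rise to a short minimal complex.

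\subsection{Notation and conventions}

\begin{itemize}
\item Bundles are holomorphic, or equivalently algebraic, unless they are called topological. A bundle \emph{splits} if it is a direct sum of line bundles.
\item $S=\C[z_0,\ldots,z_n]$, and $\C$ is regarded as the graded $S$-module $S/(z_0,\ldots,z_n)$.
\item $H^i_*(E)$ is defined for all $i$, and is zero unless $0\leq i\leq n$.
\item Complexes are cohomologically graded. A bounded complex of bundles \emph{represents} $E$ if it is quasi-isomorphic to $E$ placed in degree $0$.
\item On a smooth projective variety we regard the Chern class $c_i$ as an element of $H^i(\Omega^i)$. On $\CP^n$, we have $h^m\neq 0$ exactly when $m\leq n$.
\end{itemize}

\section{Chern classes acting on Hodge cohomology}\label{sec:hodge}

Let $Z$ be a smooth projective variety and let $K$ be a bounded complex of bundles on $Z$. We consider the hypercohomology groups
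\[\HH^{p,t}(K)=\mathbb H^{p+t}(Z,\Omega_Z^p\otimes K),\qquad \HH(K)=\bigoplus_{p,t}\HH^{p,t}(K).\]
They depend only on the quasi-isomorphism class of $K$, and short exact sequences of complexes give long exact sequences in $t$. Wedge product makes $\HH(K)$ a module over $\bigoplus_pH^p(\Omega^p_Z)$, compatibly with these sequences. Together with evaluation, it also gives a pairing
\[\langle-,-\rangle\colon\HH^{q,-t}(K^\vee)\otimes\HH^{p,t}(K)\to H^{p+q}(\Omega_Z^{p+q}),\]
which commutes with pullback along morphisms of smooth projective varieties.

For a bundle $E$, a class in $\HH^{p,t}(E)$ is represented by a $\dbar$-closed $E$-valued form of type $(p,p+t)$. The total degree of this form has the parity of $t$.

Fix a Hermitian metric on a rank $r$ bundle $E$. Let $\nabla=\nabla'+\dbar$ be its Chern connection, and put $\Theta=\frac{\sqrt{-1}}{2\pi}\nabla^2$. This is a $\dbar$-closed $\End(E)$-valued form of type $(1,1)$. The coefficients of $\det(1+z\Theta)=\sum_ic_i(\Theta)z^i$ are $\dbar$-closed forms representing the Chern classes.

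\begin{lemma}\label{lem:atiyah}
If $x$ is a $\dbar$-closed $E$-valued form, then $\Theta x$ is $\dbar$-exact.
\end{lemma}
\begin{proof}
The curvature has type $(1,1)$, so $\nabla^2=\nabla'\dbar+\dbar\nabla'$. Hence $\nabla^2x=\dbar(\nabla'x)$.
\end{proof}

\begin{prop}\label{prop:top}
The top Chern class $c_r(E)$ annihilates $\HH(E)$.
\end{prop}
\begin{proof}
In a local frame the entries of $\Theta$ are $2$-forms, so they commute. The Cayley--Hamilton theorem gives
\[\sum_{i=0}^r(-1)^ic_i(\Theta)\,\Theta^{r-i}=0.\]
Apply this to a $\dbar$-closed form $x$. The terms with $i<r$ are $\dbar$-exact by Lemma~\ref{lem:atiyah}, and therefore so is $c_r(\Theta)x$.
\end{proof}

Odd classes satisfy further relations, which involve the lower Chern classes.

\begin{prop}\label{prop:odd}
Let $t$ be odd, and let $x\in\HH^{p,t}(E)$ and $y\in\HH^{q,-t}(E^\vee)$. Then
\[c_{r-k}(E)\,\langle y,x\rangle^{k+1}=0\qquad\text{for }0\leq k\leq r.\]
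\end{prop}
\begin{proof}
Choose representing forms. In a local frame, $x$ is a column and $y$ is a row of forms of odd degree. Then $u=xy$ is a $\dbar$-closed $\End(E)$-valued form of even degree, and $v=yx$ is a $\dbar$-closed scalar form representing $\langle y,x\rangle$. We have $u^2=vu$. Since odd forms anticommute, we also have $\tr u=-v$. Thus $\tr(u^m)=-v^m$ for $m\geq 1$.

Let $z$ and $\epsilon$ be indeterminates, and put $A=z\Theta+\epsilon u$. The entries of $A$ commute. Any word containing both $\Theta$ and $u$ has a cyclic rotation containing $\Theta u=(\Theta x)y$, which is $\dbar$-exact by Lemma~\ref{lem:atiyah}. So in Dolbeault cohomology
\[\tr(A^m)=z^m\tr(\Theta^m)-\epsilon^mv^m.\]
Substituting into $\det(1+A)=\exp\sum_{m\geq1}(-1)^{m-1}\tr(A^m)/m$, we obtain an identity of power series with coefficients in cohomology:
\[\det(1+A)=\Big(\sum_ic_i(E)z^i\Big)\,(1+\epsilon v)^{-1}.\]
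As $A$ is an $r\times r$ matrix, the left side has total degree at most $r$ in $z$ and $\epsilon$. Hence the coefficient of $z^{r-k}\epsilon^{k+1}$ on the right side is zero.
\end{proof}

\section{Minimal complexes and Chern roots}\label{sec:complexes}

We now work on $\CP^n$.

\begin{defn}\label{def:minimal}
Let $F$ be a bounded complex in which each term is given as a finite direct sum of line bundles. A \emph{summand} $e$ is one of these line bundles. It has a \emph{degree} $t(e)$ and a \emph{twist} $j(e)$, meaning that $e=\cO(j(e))\subset F^{t(e)}$. We write $e\to e'$ if the component of the differential from $e$ to $e'$ is nonzero. The complex is \emph{minimal} if $e\to e'$ implies $j(e)<j(e')$. A \emph{path of length $\ell\geq 0$} is a sequence $e_0\to e_1\to\cdots\to e_\ell$.
\end{defn}

Along a path in a minimal complex, the degree goes up by one at each step and the twist strictly increases. The dual of a minimal complex is minimal.

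\begin{lemma}\label{lem:torsion}
Let $K$ be a complex with at most $m$ nonzero terms, each a sum of line bundles $\cO(k)$ with $k\neq 0$. Then $h^m$ annihilates $\HH(K)$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:top}, the class $kh$ annihilates $\HH(\cO(k))$. This proves the case $m=1$. In general, the last nonzero term of $K$ is a subcomplex, and the claim follows by induction from the long exact sequence.
\end{proof}

The next result is the main construction. We state it for a map between two complexes, as needed in Section~\ref{sec:betti}. Until then we use only the identity map.

\begin{prop}\label{prop:dual}
Let $f\colon F\to F'$ be a quasi-isomorphism of minimal complexes representing a bundle $E$. Let $e$ and $e'$ be summands of $F$ and $F'$, both of degree $t$ and twist $j$, such that the component of $f$ from $e$ to $e'$ is nonzero. Let $p$ be the greatest length of a path starting at $e$, and let $q$ be the greatest length of a path ending at $e'$. Then there are classes
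\[x\in\HH^{p,t}(E(-j)),\qquad y\in\HH^{q,-t}(E^\vee(j))\]
with $\langle y,x\rangle=h^{p+q}$. If $p=0$, we may take for $x$ the class of the inclusion of $e$ in $F$.
\end{prop}
\begin{proof}
After twisting we may assume $j=0$. Let $P$ be the sum of all summands of $F$ that lie on a path starting at $e$. It is a subcomplex of $F$, and there is an exact sequence of complexes
\[0\to P_+\to P\to\cO[-t]\to 0,\]
in which the quotient is $e$. The complex $P_+$ lies in degrees $t+1,\ldots,t+p$, and all of its twists are positive. By Lemma~\ref{lem:torsion}, $h^p$ annihilates $\HH(P_+)$. In particular it annihilates the image of $1\in\HH^{0,t}(\cO[-t])$ under the connecting map. Hence $h^p\in\HH^{p,t}(\cO[-t])$ lifts to a class $\tilde x\in\HH^{p,t}(P)$.

Let $Q$ be the sum of all summands of $F'$ that lie on a path ending at $e'$. It is a quotient complex of $F'$ containing $e'$ as a subcomplex, and all of its other summands have negative twist. The argument above, applied to the dual of $F'$, gives a class $\tilde y\in\HH^{q,-t}(Q^\vee)$ that restricts to $h^q$ on $e'$.

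Let $x$ and $y$ be the images of $\tilde x$ and $\tilde y$ in $\HH(F)=\HH(E)$ and $\HH(F'^\vee)=\HH(E^\vee)$. Their pairing is computed from $\tilde x$, $\tilde y$ and the composite
\[P\to F\xrightarrow{f}F'\to Q.\]
There are no nonzero maps $\cO(a)\to\cO(b)$ with $a>b$. So this composite factors as $P\to e\to e'\to Q$, where the middle map is a nonzero constant. Therefore $\langle y,x\rangle$ is a nonzero constant times $h^{p+q}$, and we rescale $y$.
\end{proof}

\begin{cor}\label{cor:root}
In the situation of Proposition~\ref{prop:dual}, suppose that $E$ has rank $r$ and that $p+q\leq n-r$. Then $c_r(E(-j))=0$.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:top} we have $c_r(E(-j))\,x=0$. Pairing with $y$ gives $c_r(E(-j))\,h^{p+q}=0$. Since $c_r(E(-j))$ is a multiple of $h^r$ and $h^{r+p+q}\neq 0$, the multiple is zero.
\end{proof}

\begin{prop}\label{prop:roots}
Let $F$ be a minimal complex representing a bundle $E$ of rank $r\leq n$, and suppose that every path in $F$ has length at most $n-r$. Then the set of twists of $F$ equals the set of Chern roots of $E$. The multiplicity of a root $j$ is
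\[k_j=\sum_{j(e)=j}(-1)^{t(e)}.\]
In particular $k_j\geq 1$ for every twist $j$, and $\sum_jk_j=r$.
\end{prop}
\begin{proof}
Let $e$ be a summand of twist $j$. Apply Corollary~\ref{cor:root} to the identity of $F$, with $e'=e$. Here $p+q$ is the greatest length of a path through $e$. We get
\[0=c_r(E(-j))=\prod_{i=1}^r(\lambda_i-j)\,h^r,\]
so $j$ is a Chern root. (For $r=0$, this says that $F$ has no summands.) Comparing the Chern characters of $E$ and $F$ gives
\[\sum_{i=1}^r\lambda_i^m=\sum_e(-1)^{t(e)}j(e)^m\qquad\text{for }0\leq m\leq n.\]
At most $r\leq n$ distinct numbers occur among the $\lambda_i$ and the $j(e)$. By the Vandermonde determinant, each of them has the same total coefficient on the two sides.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Write $\Gamma=\{a+1,\ldots,a+r-1\}$ and put $b=n-r-a$, so that $a,b\geq 0$. By Proposition~\ref{prop:horrocks}, $E$ is represented by a minimal complex concentrated in degrees $-b,\ldots,a$. Its paths have length at most $a+b=n-r$. By Proposition~\ref{prop:roots}, every Chern root is a twist, and so is an integer.
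\end{proof}

\section{Splitting}\label{sec:split}

Proposition~\ref{prop:roots} leaves open the possibility that summands of even and odd degree cancel in the sum $k_j$. In this section we rule out such cancellation.

\begin{thm}\label{thm:complex}
Let $F$ be a minimal complex on $\CP^n$ representing a bundle $E$ of rank $r\leq n$, and suppose that every path in $F$ has length at most $n-r$. Then $F$ is concentrated in degree $0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $E$ is slope semistable;
\item[(b)] $n\geq 3r-3$;
\item[(c)] $F^t=0$ for all $t\geq 2$, or $F^t=0$ for all $t\leq-2$.
\end{enumerate}
\end{thm}
\begin{proof}
Since $F$ has cohomology only in degree $0$, it is enough to show that its differential vanishes. If $r\leq 1$, then $F$ has at most one twist by Proposition~\ref{prop:roots}, and this follows from minimality. So assume $r\geq 2$.

\smallskip
(a) Bogomolov's inequality \cite[Theorem 7.3.1]{HL} states that a slope semistable bundle satisfies $(2rc_2-(r-1)c_1^2)\,h^{n-2}\geq 0$. In terms of Chern roots, this reads
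\[-\sum_{i<i'}(\lambda_i-\lambda_{i'})^2\geq 0.\]
The roots are integers by Proposition~\ref{prop:roots}, so they are all equal. Thus $F$ has a single twist, and its differential vanishes.

\smallskip
(b) We show that $F$ has no summand of odd degree. Suppose otherwise, and among the summands of odd degree choose $e$ so that $k=k_{j(e)}$ is as small as possible. Put $j=j(e)$, and let $\ell$ be the greatest length of a path through $e$.

The $\ell+1$ summands on such a path have distinct twists, and at least $\ell/2$ of them have odd degree. By Proposition~\ref{prop:roots}, each of these twists is a Chern root of multiplicity at least $1$. By the choice of $e$, those of the odd summands have multiplicity at least $k$. The multiplicities of all the roots add up to $r$. Hence $r\geq\ell+1+(k-1)\ell/2$, that is,
\begin{equation}\label{eq:count}
(k+1)\ell\leq 2(r-1).
\end{equation}

Proposition~\ref{prop:dual} gives odd classes $x\in\HH(E(-j))$ and $y\in\HH(E^\vee(j))$ with $\langle y,x\rangle=h^\ell$. By Proposition~\ref{prop:odd},
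\[c_{r-k}(E(-j))\,h^{(k+1)\ell}=0.\]
Exactly $k$ Chern roots of $E(-j)$ are zero, so $c_{r-k}(E(-j))$ is a nonzero multiple of $h^{r-k}$. It follows that $r-k+(k+1)\ell>n$. But $k\geq 1$ and \eqref{eq:count} give
\[r-k+(k+1)\ell\leq 3r-3\leq n,\]
a contradiction. So all summands have even degree, and the differential vanishes.

\smallskip
(c) After dualizing we may assume that $F^t=0$ for $t\geq 2$. We argue by induction on $r$. Let $j$ be the largest twist. Since $k_j\geq 1$, there is a summand $e$ of twist $j$ and even degree $t$, and necessarily $t\leq 0$. No path of positive length starts at $e$. So $e$ is a subcomplex, and it defines a class $x\in H^t(E(-j))$. By Proposition~\ref{prop:dual}, there is a class $y$ with $\langle y,x\rangle=h^q$ for some $q\leq n-r$. In particular $x\neq 0$, so $t=0$ and $x$ is a section of $E(-j)$.

We claim that $x$ has no zeros. Otherwise its zero locus has an irreducible component $Y$ of dimension at least $n-r\geq q$. On a resolution $\tilde Y$ of $Y$ the pullback of $x$ is zero, and hence so is the pullback of $h^q$. This is impossible, because $\int_{\tilde Y}h^{\dim Y}=\deg Y>0$.

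Thus $E/\cO(j)$ is a bundle of rank $r-1$. It is represented by the minimal complex $F/e$, which again satisfies the hypotheses of (c). By induction $F/e$ is concentrated in degree $0$, and therefore so is $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Take the complex used in the proof of part (i), which lies in degrees $-b,\ldots,a$. If $\Gamma$ contains $1$ or $2$, then $a\leq 1$. If it contains $n-1$ or $n-2$, then $b\leq 1$. So in each of the three cases Theorem~\ref{thm:complex} applies, and $E\cong F^0$ splits.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) Let $\Gamma$ be a gap of length $\max(r-1,3r-8)$. If $\Gamma$ meets $\{1,2,n-2,n-1\}$, then so does some gap of length $r-1$ inside it, and Theorem~\ref{thm:main}(ii)(c) applies. Otherwise $\Gamma\subset\{3,\ldots,n-3\}$. Then $3r-8\leq n-5$, and (ii)(b) applies.

(ii) Since $n\geq 6$, the Picard group of $X$ is generated by $\cO_X(1)$ \cite{Lar}. The Serre construction \cite[\S I.5]{OSS} then gives a rank two bundle $E$ and an exact sequence
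\[0\to\cO\to E\to\mathcal I_X(c)\to 0,\]
such that $X$ is a complete intersection if $E$ splits. For $1\leq i\leq n-2$ the sequence identifies $H^i_*(E)$ with a shift of $H^i_*(\mathcal I_X)$. Now use (i).

(iii) By Theorem~\ref{thm:main}, a holomorphic structure on $V$ has no gap of length $r-1$. The set $\{1,\ldots,n-1\}$ contains $\lfloor(n-1)/(r-1)\rfloor$ disjoint intervals of that length.
\end{proof}

\subsection{Degeneracy loci of graded complexes}

Theorem~\ref{thm:complex} can be read as a bound on codimension that does not depend on the ranks of the individual terms of a complex.

\begin{cor}\label{cor:height}
Let $F$ be a complex of finitely generated graded free $S$-modules, concentrated in $w+1$ consecutive degrees, whose differential is nonzero and vanishes at the origin. Let $\Sigma\subset\C^{n+1}$ be the set of points at which the fiber of $F$ has cohomology outside degree $0$. Assume $\Sigma\neq\C^{n+1}$, and put $r=\sum_t(-1)^t\rank F^t$. Then
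\[\codim\Sigma\leq\max(r+w,\,3r-3).\]
If $F^t=0$ for all $t\geq 2$, or for all $t\leq-2$, then $\codim\Sigma\leq r+w$.
\end{cor}
\begin{proof}
The set $\Sigma$ is a closed cone containing the origin. Let $m$ be its codimension. A general linear subspace of dimension $m$ meets $\Sigma$ only at the origin. On the corresponding $\CP^{m-1}$, the complex $F$ defines a minimal complex that represents a bundle of rank $r$ and has paths of length at most $w$. If the stated bound failed, Theorem~\ref{thm:complex}(b) or (c) would show that $F$ is concentrated in degree $0$. This contradicts the assumption on the differential.
\end{proof}

For $r=0$ this recovers the graded intersection theorem of Peskine and Szpiro \cite{PS} over $S$. For a free resolution it is a form of the syzygy theorem. The new case is that of a complex extending on both sides of degree $0$.

\section{Syzygies of the cohomology modules}\label{sec:betti}

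Fix $E$ and $k$ as in Theorem~\ref{thm:betti}, and abbreviate $H^i=H^i_*(E)$. Let $M_i$ be the truncations defined in Appendix~\ref{app:horrocks}, and put
\[T^t_i=H^t(M_i\otimes^L_S\C)_k.\]
These are finite-dimensional vector spaces, and they vanish for $i<0$ and for $i\geq n$. The triangles $M_{i-1}\to M_i\to H^i[-i]$ give exact sequences
\begin{equation}\label{eq:les}
\Tor_{i-t+1}(H^i,\C)_k\to T^t_{i-1}\to T^t_i\to\Tor_{i-t}(H^i,\C)_k\to T^{t+1}_{i-1}.
\end{equation}

\begin{lemma}\label{lem:zero}
For all $i$ and $t$, the map $T^t_i\to T^t_{i+r-1}$ is zero.
\end{lemma}
\begin{proof}
We may assume $i\geq 0$ and $i+r-1\leq n-1$. Let $F$ and $F'$ be the sheafified minimal free resolutions of $M_i$ and $M_{i+r-1}$. By Proposition~\ref{prop:horrocks} with $g=0$, both represent $E$, the complex $F$ lies in degrees at most $i$, and $F'$ lies in degrees at least $-(n-i-r)$. The map $M_i\to M_{i+r-1}$ lifts to the resolutions and induces a quasi-isomorphism $f\colon F\to F'$.

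The spaces $T^t_i$ and $T^t_{i+r-1}$ have bases indexed by the summands of $F$ and $F'$ of degree $t$ and twist $-k$. The map between them is given by the corresponding components of $f$. Suppose one of these components, from $e$ to $e'$, is nonzero. In the notation of Proposition~\ref{prop:dual}, we have $p\leq i-t$ and $q\leq t+n-i-r$. So $p+q\leq n-r$, and Corollary~\ref{cor:root} gives $c_r(E(k))=0$, contrary to assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
Put $t=i-s$. By \eqref{eq:les},
\[\beta_{s,k}(H^i)\leq\dim T^t_i+\dim T^{t+1}_{i-1}.\]
The composite $T^t_i\to T^t_{i+1}\to\cdots\to T^t_{i+r-1}$ is zero by Lemma~\ref{lem:zero}. So $\dim T^t_i$ is at most the sum of the dimensions of the kernels of its $r-1$ factors. By \eqref{eq:les}, this sum is at most $\sum_{m=1}^{r-1}\beta_{s+m+1,k}(H^{i+m})$.

Likewise, the composite $T^{t+1}_{i-r}\to\cdots\to T^{t+1}_{i-1}$ is zero. So $\dim T^{t+1}_{i-1}$ is at most the sum of the dimensions of the cokernels of its factors. By \eqref{eq:les}, this sum is at most $\sum_{m=1}^{r-1}\beta_{s-m-1,k}(H^{i-m})$.
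\end{proof}

In rank two, this gives a quantitative version of Theorem~\ref{thm:main}(i).

\begin{cor}\label{cor:initial}
Let $E$ be a rank two bundle on $\CP^n$ for which $c_1^2-4c_2$ is not a perfect square. For $0\leq i\leq n-2$ and all $k$, the number of minimal generators of $H^i_*(E)$ of degree $k$ is at most $\beta_{2,k}(H^{i+1}_*(E))$. In particular, if $m_i$ is the least integer with $H^i(E(m_i))\neq 0$, then $m_{i+1}\leq m_i-2$.
\end{cor}
\begin{proof}
The hypothesis implies $c_2(E(k))\neq 0$ for every integer $k$. Take $s=0$ in Theorem~\ref{thm:betti}. For the last statement, note that a second syzygy of degree $k$ requires a generator of degree at most $k-2$.
\end{proof}

The last inequality is attained by the Horrocks--Mumford bundle \cite{HM}. When it is normalized to have $c_1=-1$, it has $m_1=0$ and $m_2=-2$.

\appendix

\section{Horrocks complexes}\label{app:horrocks}

The construction in this appendix is due to Horrocks \cite{Hor}. We give a proof in order to have the exact range of degrees.

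Let $E$ be a bundle on $\CP^n$, and let $M$ be the \v{C}ech complex of $\bigoplus_kE(k)$ for the standard affine cover. It is a complex of graded $S$-modules with $H^i(M)=H^i_*(E)$. Each of its terms is a sum of modules on which some coordinate acts invertibly, so
\begin{equation}\label{eq:acyclic}
M\otimes^L_S\C=0.
\end{equation}
Let $M_i=\tau_{\leq i}M$ be the canonical truncation. Thus $M_i\simeq0$ for $i<0$, and $M_i\simeq M$ for $i\geq n$.

\begin{prop}\label{prop:horrocks}
Let $a,g\geq 0$ with $a+g\leq n-1$, and suppose that $H^i_*(E)=0$ for $a<i\leq a+g$. Put $b=n-1-a-g$. Then $M_a$ has a finite minimal graded free resolution concentrated in degrees $-b,\ldots,a$. Its sheafification is a minimal complex representing $E$.
\end{prop}
\begin{proof}
The module $H^0_*(E)$ is finitely generated. By Serre vanishing and duality, $H^i_*(E)$ has finite length for $1\leq i\leq n-1$. So $M_a$ has bounded, finitely generated cohomology, and it has a finite minimal graded free resolution $F$, with
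\[F^t\otimes_S\C=H^t(M_a\otimes^L_S\C).\]
The right side vanishes for $t>a$.

By \eqref{eq:acyclic}, $H^t(M_a\otimes^L_S\C)\cong H^{t-1}(\tau_{>a}M\otimes^L_S\C)$. The complex $\tau_{>a}M$ has cohomology only in degrees at least $a+g+1$, and the Koszul resolution of $\C$ has length $n+1$. Hence this group vanishes unless $t-1\geq a+g-n$, that is, unless $t\geq-b$.

Modules of finite length sheafify to zero, so the sheafification of $F$ represents $E$. The entries of its differential are forms of positive degree, so it is minimal in the sense of Definition~\ref{def:minimal}.
\end{proof}

\end{document}
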